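\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{subsection}

\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Gm}{\Gamma}
\newcommand{\gm}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\dt}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\hra}{\hookrightarrow}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lie}{\operatorname{Lie}}
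\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Endoscopic character identities]{Endoscopic character identities for depth zero representations over an arbitrary local field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the endoscopic character identities for the cuspidal representations attached to non-singular depth zero characters of unramified elliptic tori. Nothing is assumed about the characteristic of the local field, its residual characteristic, or the size of its residue field. In particular, the endoscopic decomposition of Kazhdan and Varshavsky holds unconditionally.
\end{abstract}
\maketitle

\section*{Introduction}

Let $E$ be a non-archimedean local field with absolute Galois group $\Gm$ and residue field $\mathbb F_q$ of characteristic $p$. Let $G$ be a connected reductive group over $E$, and let $a_0:T\hra G$ be an embedding of an unramified elliptic maximal torus. A non-singular depth zero character $\theta$ of $T(E)$ and an embedding $a$ stably conjugate to $a_0$ define a cuspidal representation $\pi_{a,\theta}$ of $G(E)$, induced from a Deligne--Lusztig representation. The constituents of the $\pi_{a,\theta}$ make up an $L$-packet, and each $\ka\in\wh T^\Gm$ gives a virtual character
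\[
\chi_{a_0,\ka,\theta}=e(G)\sum_a\lan\inv(a_0,a),\ka\ran\,\Theta_{\pi_{a,\theta}},
\]
where $e(G)=(-1)^{\operatorname{rk}_E G^{\rm ad}}$. The pair $(T,\ka)$ also determines an endoscopic group $H\supset T$. The conjectures of Langlands predict that $\chi_{a_0,\ka,\theta}$ is the transfer of the stable character of $H(E)$ attached to $(T,\theta)$.

Kazhdan and Varshavsky \cite[Thm.~2.1.6]{KV1} proved the part of this prediction which does not involve representations of $H$: the character $\chi_{a_0,\ka,\theta}$ is $\mathcal E$-stable for the relevant endoscopic triple $\mathcal E$, compatibly with inner twistings. They assume that $E$ has characteristic zero and that $G$ has a property $(vg)_{a_0}$, which excludes small $p$ and small $q$. Stability for $\ka=1$ was also obtained by DeBacker and Reeder \cite{DR}. The transfer identity was proved by Kaletha \cite{Kal}, and extended to positive depth by Fintzen, Kaletha and Spice \cite{FKS}; see also \cite{KV2}. These works pass to the Lie algebra and need $p$ to be large. In \cite{FKS} the condition is $p\geq(2+e)n$, where $e$ is the ramification index of $E/\mathbb Q_p$ and $n$ is the dimension of a faithful representation of $G$. Over $\mathbb F_q((t))$, Bezrukavnikov and Varshavsky \cite{BV} proved $\mathcal E$-stability for $p$ greater than twice the Coxeter number. For elliptic Fargues--Scholze packets, stability and endoscopic decomposition are known for all $p$ \cite{Fu1,KV3}, and the Fargues--Scholze parameters of depth zero representations are studied in \cite{Fu2,Co}. These results bear on the decomposition, but they do not identify the function on $H$ which is being transferred.

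The goal of this paper is to prove the transfer identity with no restriction on $E$ (Theorem~\ref{T:main} and Corollary~\ref{C:main}). In characteristic zero it is an identity of distributions. In positive characteristic it is an identity of functions on the strongly regular set. The theorem of Kazhdan and Varshavsky, freed from its hypotheses on $E$, is a consequence.

The proof stays on the group. By the topological Jordan decomposition and induction, the two sides agree at elliptic elements, except possibly at central translates of topologically unipotent ones. There the identity does not depend on $\theta$, and a geometric argument lets us enlarge the residue field. So we may take $\theta$ regular.

If $H=G$, we apply a Hecke operator. By a theorem of Hansen, Kaletha and Weinstein \cite{HKW}, the failure of stability is measured by an integer. This integer is small, because the norm of our character is concentrated on very regular elements. The idea of deducing stability from \cite{HKW} is due to Fu \cite{Fu1}, and the norm estimate is of the kind used by Henniart and by Chan and Oi \cite{CO}.

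If $H\neq G$, the two sides have the same elliptic norm. It is then enough to show that the transfer from $H$ is orthogonal to the unipotent Deligne--Lusztig characters. This is the main new step. We transfer to $G(E_n)\rtimes\si$, where $E_n/E$ is unramified of degree $n$, and show that no representation with Iwahori-fixed vectors occurs. By Shintani descent this is a statement about the trace of the $n$-th power of Frobenius on the cohomology of a Deligne--Lusztig variety, and we set $n=0$. The comparison of elliptic norms and the use of unitary principal series have precedents in \cite{Ha,LMW}. The fundamental lemma, standard and twisted, is an input.

Section 1 contains the definitions and the formal reductions. Section 2 states the main theorem and proves it in characteristic zero. Appendix A proves the result on twisted characters used in Subsection 2.4. Appendix B passes to positive characteristic by the method of close fields.

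\section*{Notation and Conventions}

We write $\cO$, $\varpi$, $v$ and $k=\mathbb F_q$ for the ring of integers, a uniformizer, the valuation and the residue field of $E$. The unramified extension of degree $n$ is $E_n$, with residue field $k_n$. The completed maximal unramified extension is $\breve E$, with Frobenius $\si$. We fix an isomorphism $\ov{\mathbb Q}_\ell\cong\mathbb C$.

An unramified group $G$ comes with a reductive model over $\cO$, and $K_G=G(\cO)$. A quasi-isogeny is a homomorphism which maps center to center and induces an isomorphism of adjoint groups. For a torus $S$, the group $H^1(E,S)=X_*(S)_{\Gm,\rm tor}$ is paired with $\wh S^\Gm$ by Tate--Nakayama duality.

For a strongly regular $\gm$ with centralizer $S$ we put $D_G(\gm)=\prod_\alpha|\alpha(\gm)-1|$, the product being over the roots of $S$. Elliptic elements are always assumed strongly regular. A compact element has a topological Jordan decomposition $\gm=\dt u$, with $\dt$ of finite order prime to $p$ and $u$ topologically unipotent. It lies in a parahoric subgroup if and only if it is killed by the Kottwitz homomorphism.

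\section{Basic definitions and constructions}

\subsection{Deligne--Lusztig functions}

\begin{Emp}
{\bf Data.} A {\em datum} is a triple $(G,T,\ka)$, where $G$ is an unramified group, $T\subset G$ is an elliptic maximal torus defined over $\cO$, and $\ka\in\wh T^\Gm$. Every stable class of unramified elliptic maximal tori contains such a $T$. Let $\ov T$ be its special fiber and $W$ the absolute Weyl group. Let $H$ be the unramified group with maximal torus $T$ over $\cO$ whose coroots are the coroots $\alpha^\vee$ of $G$ with $\alpha^\vee(\ka)=1$, and let $W_H\subset W$ be its Weyl group. Then $H$ is an elliptic endoscopic group of $G$. We fix a bounded unramified embedding ${}^LH\hra{}^LG$.
\end{Emp}

\begin{Emp}
{\bf Pure inner forms.} Let $G_b$ be the twist of $G$ by a cocycle $b$ of $\Gm$ in $G$. We identify the conjugacy classes of twists by cohomologous cocycles. Since $T$ is elliptic, each class in $H^1(E,G)$ has a representative $\si\mapsto\lambda(\varpi)$ with $\lambda\in X_*(T)$.

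Let $\gm\in G_b(E)$ be strongly regular with centralizer $S$. If $\gm'=g\gm g^{-1}\in G_{b'}(E)$ with $g\in G(E^{\rm sep})$, we call $\gm'$ stably conjugate to $\gm$, and let $\inv(\gm,\gm')\in H^1(E,S)$ be the class of $\tau\mapsto g^{-1}b'_\tau\tau(g)b_\tau^{-1}$. This invariant is a bijection from the set of conjugacy classes in $\bigsqcup_bG_b(E)$ stably conjugate to $\gm$ onto $H^1(E,S)$.

An $E$-embedding $a:T\hra G_b$ is {\em admissible} if it is $G(E^{\rm sep})$-conjugate to the inclusion. In the same way, conjugacy classes of admissible embeddings into all the $G_b$ are classified by an invariant $\inv(a)\in H^1(E,T)$. We put $\ka(a)=\lan\inv(a),\ka\ran$.
\end{Emp}

\begin{Emp}\label{E:fixed}
{\bf Fixed points.} Let $\gm$ be compact and strongly regular, and let $F/E$ be a finite Galois extension splitting its centralizer $S$. Every $\gm$-fixed point of the building of $G_b(F)$ lies within distance $c\max_\alpha v(\alpha(\gm)-1)$ of the apartment of $S$, where $c$ depends only on the root system \cite[\S4]{MS}. The projection to this apartment is Galois equivariant. Hence the $\gm$-fixed points of the building of $G_b(E)$ lie within the same distance of the Galois-fixed part of the apartment. If $\gm$ is elliptic, this part is a single point of the reduced building.
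\end{Emp}

\begin{Emp}\label{E:chi}
{\bf The functions $\chi^\ka_{G,\theta}$.} An admissible $a:T\hra G_b$ determines a vertex $x_a$ of the reduced building. Let $G_a\subset G_b(E)$ be its parahoric subgroup, $G_a^+$ the pro-unipotent radical, and $L_a$ the reductive quotient. Then $\ov T$ is an elliptic maximal torus of $L_a$. For a character $\theta$ of $\ov T(k)$, let $\phi_{a,\theta}$ be the inflation to $G_a$ of the Deligne--Lusztig virtual character $R^\theta_{\ov T}$ of $L_a(k)$, extended by zero.

Write $a\approx a'$ if $a'$ is $G_a$-conjugate to $a$. For a compact strongly regular $\gm\in G_b(E)$ put
\begin{equation}\label{Eq:chi}
\chi^\ka_{G,\theta}(\gm)=\sum_a\ka(a)\phi_{a,\theta}(\gm),
\end{equation}
where $a$ runs over the admissible embeddings into $G_b$ modulo $\approx$. If $\gm$ is elliptic, the sum is finite by \ref{E:fixed}. If $\theta$ is non-singular and $\gm$ lies in the parahoric subgroup of a vertex $o$, we sum over the $a$ with $x_a$ in a large ball centered at $o$. The result stabilizes by Lemma~\ref{L:radius}. We use \eqref{Eq:chi} only in these two cases. If $\gm$ lies in no parahoric subgroup, all its terms vanish.

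Let $\theta$ be non-singular, and extend it to $T(E)$. The representation $\pi_{a,\theta}$ is induced from $Z(G)(E)G_a=a(T(E))G_a$, whose compact elements form $G_a$ \cite[Cor.~2.2.7]{KV1}. So the formula for an induced character shows that, on compact elements,
\begin{equation}\label{Eq:char}
\chi^\ka_{G,\theta}=e(G_b)\sum_{a/{\rm conj}}\ka(a)\Theta_{\pi_{a,\theta}}=\ka(a_0)\chi_{a_0,\ka,\theta}.
\end{equation}
\end{Emp}

\subsection{Transfer}

\begin{Emp}
{\bf Matching elements.} Let $\gm\in G_b(E)$ be strongly regular with centralizer $S$. Let $J(\gm)$ be the $W$-torsor of isomorphisms $j:S\to T$ over $E^{\rm sep}$ induced by conjugation in $G$. The stable classes $\gm_H$ in $H(E)$ matching $\gm$ correspond to the $\Gm$-stable cosets $W_Hj\subset J(\gm)$, with $\gm_H$ conjugate to $j(\gm)$ \cite[Cor.~2.2]{Ko1}. Such a class determines $\xi=\wh j(\ka)\in\wh S^\Gm$.

Let $\Delta(\gm_H,\gm)$ be the Langlands--Shelstad factor \cite{LS} without the term $\Delta_{IV}$. We use the sign convention, called $\Delta'$ in \cite{KS}, for which
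\begin{equation}\label{Eq:equiv}
\Delta(\gm_H,\gm')=\lan\inv(\gm,\gm'),\xi\ran\,\Delta(\gm_H,\gm).
\end{equation}
This formula extends $\Delta$ from $G$ to all the $G_b$ \cite[\S2.2]{Kal}. We normalize $\Delta$ so that the fundamental lemma holds:
\begin{equation}\label{Eq:FL}
D_H(\gm_H)^{1/2}SO_{\gm_H}(1_{K_H})=\sum_{\gm\in G(E)/{\rm conj}}\Delta(\gm_H,\gm)D_G(\gm)^{1/2}O_\gm(1_{K_G}).
\end{equation}
Here $K_G$ and $K_H$ have volume one, and the same measure on $S(E)$ is used on both sides. The fundamental lemma is known for every $p$, by \cite{Ng,Wa,Ha} in characteristic zero and by \cite{BI} in positive characteristic. We have $|\Delta|=1$.

Call $\gm_H$ {\em integral} if it is stably conjugate to an element of $K_H$. Then the left side of \eqref{Eq:FL} is positive, so \eqref{Eq:equiv} and \eqref{Eq:FL} determine $\Delta(\gm_H,\cdot)$.
\end{Emp}

\begin{Def}
For a function $h$ on $H(E)$ put
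\[
Uh(\gm)=\sum_{\gm_H}\Delta(\gm_H,\gm)\bigl(D_H(\gm_H)/D_G(\gm)\bigr)^{1/2}h(\gm_H),
\]
where $\gm_H$ runs over representatives of the stable classes matching $\gm$. For stable $h$, this is the map on functions which is dual to the transfer of orbital integrals. The {\em character identity} at $\gm$ is the equality
\begin{equation}\label{Eq:main}
\chi^\ka_{G,\theta}(\gm)=U\chi^1_{H,\theta}(\gm)
\end{equation}
for every choice of the representatives. For $\ka=1$ it says that $\chi^1_{G,\theta}$ is constant on stable classes in $\bigsqcup_bG_b(E)$.

We say that the datum has {\em property} (Gr) if \eqref{Eq:main} holds at all elliptic topologically unipotent $\gm\in\bigsqcup_bG_b(E)$. At such $\gm$ both sides are sums of Green functions and do not depend on $\theta$.
\end{Def}

\subsection{Reduction formula}

We identify $\ov T(k)$ with the group of elements of $T(\cO)$ of finite order prime to $p$. For $t\in\ov T(k)$, let $G_t$ and $H_t$ be the connected centralizers of $t$, with Weyl groups $W_t$ and $W_{H_t}$. Then $(G_t,T,\ka)$ is a datum with endoscopic group $H_t$.

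Let $\gm=\dt u\in G_b(E)$ be compact and strongly regular, and put $J_t=\{j\in J(\gm):j(\dt)=t\}$. Let $W_tj\subset J_t$ be a $\Gm$-stable coset, and write $j=\Int g^{-1}$. Then $b'_\tau=g^{-1}b_\tau\tau(g)$ is a cocycle in $G_t$. The map $\Int g$ identifies $(G_t)_{b'}$ with the connected centralizer of $\dt$. We put $u_j=g^{-1}ug\in(G_t)_{b'}(E)$.

\begin{Lem}\label{L:red}
{\rm(a)} If $\gm$ is elliptic, then
\[
\chi^\ka_{G,\theta}(\gm)=\sum_t\theta(t)\sum_{W_tj}\chi^\ka_{G_t,1}(u_j),
\]
where $W_tj$ runs over the $\Gm$-stable cosets in $J_t$.

{\rm(b)} A strongly regular topologically unipotent element of $H(E)$ is integral if and only if it is killed by the Kottwitz homomorphism.

{\rm(c)} Only integral $\gm_H$ contribute to the right side of \eqref{Eq:main}. In particular, both sides vanish unless $\gm$ lies in a parahoric subgroup.
\end{Lem}

\begin{proof}
(a) Let $M$ be the connected centralizer of $\dt$. The character formula \cite[Thm.~4.2]{DL} gives
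\begin{equation}\label{Eq:DL}
\phi_{a,\theta}(\gm)=\sum_{a'}\theta(a'^{-1}(\dt))\,\phi^M_{a',1}(u).
\end{equation}
Here $a'$ runs over the embeddings $a'\approx a$ whose image contains $\dt$, modulo the relation $\approx$ of $M$. Indeed, both sides vanish unless $\gm\in G_a$. In that case the connected centralizer of $\ov\dt$ in $L_a$ contains $\ov u$ and is the reductive quotient of $M$ at $x_a$, and classes of embeddings lift uniquely by Hensel's lemma. Compare \cite[\S2.3]{KV1} and \cite[\S10]{DR}.

Now sum over $a$. The admissible $a'=\Int g'$ with $a'(t)=\dt$ are partitioned according to the coset $g'G_t$. Each such coset contains a $g$ with $\Int g^{-1}\in J_t$, and so determines a $\Gm$-stable coset $W_tj$. The $a'$ belonging to this coset are the compositions of $\Int g$ with the admissible embeddings $T\hra(G_t)_{b'}$, and the invariants in $H^1(E,T)$ agree.

(b) A topologically unipotent element of a parahoric subgroup lies in an Iwahori subgroup, and every Iwahori subgroup is conjugate into $K_H$.

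(c) If $\phi_{a,\theta}(\gm_H)\neq0$, then by \eqref{Eq:DL} the element $\gm_H$ is stably conjugate to some $tu^*$, where $u^*\in H_t(E)$ is topologically unipotent with trivial Kottwitz invariant. By (b) we may take $u^*\in K_{H_t}$. Finally, the Kottwitz invariant of $\gm$ is the image of that of $\gm_H$.
\end{proof}

\begin{Lem}\label{L:factor}
Let $W_{H_t}j\subset J_t$ be a $\Gm$-stable coset, and let $u_H\in H_t(E)$ be the corresponding element matching $u_j$. If $u_H$ is integral, then $\Delta_G(tu_H,\gm)=\Delta_{G_t}(u_H,u_j)$.
\end{Lem}

\begin{proof}
By \eqref{Eq:equiv} we may assume that $b=1$ and $\gm=tu$ with $u=u_j\in G_t(E)$. The roots outside $G_t$ satisfy $|\alpha(\gm)-1|=1$. So $D_G(\gm)=D_{G_t}(u)$, and similarly for $H$. The right side of \eqref{Eq:FL} is $\Delta(\gm_H,\gm)D_G(\gm)^{1/2}$ times
\[
\int_{(G/S)(E)}\lan\inv(\gm,g\gm g^{-1}),\xi\ran\,1_{K_G}(g\gm g^{-1})\,dg.
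\]
If $g\gm g^{-1}\in K_G$, then $gtg^{-1}\in K_G$. The morphism $G/G_t\to G$, $g\mapsto gtg^{-1}$, is finite over $\cO$ (compare \cite[\S7]{Ko2}). Hence $gG_t$ lies in $(G/G_t)(\cO)$, which equals $K_G/K_{G_t}$ by Lang's theorem. So the integral equals the corresponding integral for $G_t$ and $u$. In the same way $SO_{tu_H}(1_{K_H})=SO_{u_H}(1_{K_{H_t}})$, and this number is not zero. The lemma follows by comparing \eqref{Eq:FL} for $G$ and for $G_t$.
\end{proof}

\begin{Prop}\label{P:descent}
Let $\gm=\dt u$ be compact and elliptic. Suppose that $(G_t,T,\ka)$ and $(H_t,T,1)$ have property {\rm(Gr)} whenever $J_t\neq\emptyset$. Then \eqref{Eq:main} holds at $\gm$ for every $\theta$.
\end{Prop}

\begin{proof}
Apply Lemma~\ref{L:red}(a) to $G$, and then (Gr) for $(G_t,T,\ka)$. The left side of \eqref{Eq:main} becomes
\[
\sum_t\theta(t)\sum_{W_{H_t}j}\Delta_{G_t}(u_H,u_j)\bigl(D_{H_t}(u_H)/D_{G_t}(u_j)\bigr)^{1/2}\chi^1_{H_t,1}(u_H),
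\]
where $W_{H_t}j$ runs over the $\Gm$-stable cosets in $J_t$. For the right side, apply Lemma~\ref{L:red}(a) to $H$ and each $\gm_H$, noting that $J(\gm_H)$ is the coset $W_Hj$ attached to $\gm_H$. Then use (Gr) for $(H_t,T,1)$ to pass from the pure inner forms of $H_t$ to $H_t$ itself. We obtain the same sum with $\Delta_G(tu_H,\gm)$ in place of $\Delta_{G_t}(u_H,u_j)$. Now apply Lemmas~\ref{L:red}(c) and \ref{L:factor}.
\end{proof}

\subsection{Change of the center}

\begin{Lem}\label{L:isog}
{\rm(a)} Let $\pi:G'\to G$ be a quasi-isogeny over $\cO$. Put $T'=\pi^{-1}(T)$, and let $\ka'$ be the image of $\ka$. Let $\gm'\in G'_{b'}(E)$ be compact, with $\pi(\gm')$ strongly regular. Then each side of \eqref{Eq:main} is the same for $(G',\ka',\theta\circ\pi,\gm')$ as for $(G,\ka,\theta,\pi(\gm'))$.

{\rm(b)} Multiplying $\ka$ by $z\in Z(\wh G)^\Gm$ multiplies both sides of \eqref{Eq:main} on $G_b$ by $\lan b,z\ran$.
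\end{Lem}

\begin{proof}
(a) The set of admissible embeddings modulo $\approx$ depends only on the adjoint group, and Deligne--Lusztig characters are compatible with quasi-isogenies. A compact $\gm'$ lies in $G'_a$ if and only if $\pi(\gm')\in G_a$, because $\pi_1(G')\to\pi_1(G)$ is injective on torsion. So the sums \eqref{Eq:chi} agree term by term, both for $G$ and for $H$. Also $J(\gm')=J(\pi(\gm'))$.

The two sides of \eqref{Eq:FL} are integrals over $(H/S)(E)=(H'/S')(E)$ and $(G/S)(E)=(G'/S')(E)$. Since $|G'(k)|/|G(k)|=|H'(k)|/|H(k)|$, the two measures change by the same constant. So the transfer factors agree at integral $\gm_H$.

(b) is immediate from the definitions.
\end{proof}

\begin{Lem}\label{L:sharp}
Every unramified $G$ embeds by a quasi-isogeny into an unramified group $G^\sharp$ with the following properties. The center of $G^\sharp$ is a torus, which is anisotropic if $G$ is semisimple. The maps $H^1(E,G^\sharp)\to H^1(E,G^{\rm ad})$ and $(\wh{T^\sharp})^\Gm\to\wh T^\Gm$ are surjective.
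\end{Lem}

\begin{proof}
Let $Z=Z(G)$, and let $N$ kill $Z(G^{\rm der})$ and the torsion of $X^*(Z)$. The finite module $X^*(Z)/N$ is a quotient of a power of $\mathbb Z[\si]/(1+\si+\dots+\si^{d-1})$ for a suitable $d$. So $Z[N]$ embeds into an anisotropic unramified torus $C$. Put $G^\sharp=(G\times C)/Z[N]$.

The character group $X^*(Z)\times_{X^*(Z)/N}X^*(C)$ of the center is torsion free. The subgroup $G^{\rm der}C$ has center $C$, and $H^2(E,C)=0$. This gives the first surjectivity. The second holds because $\si-1$ is surjective on the dual of the anisotropic torus $G^\sharp/G$.
\end{proof}

\begin{Def}
A datum is {\em special} if $G^{\rm der}$ is simply connected and $Z(G)$ is an anisotropic torus.
\end{Def}

\begin{Cor}\label{C:special}
If all special data with a given root system have property {\rm(Gr)}, then so do all data with this root system.
\end{Cor}

\begin{proof}
Given $(G,T,\ka)$, put $G_1=(G^{\rm sc})^\sharp$. Lift the image of $\ka$ in $\wh{T^{\rm sc}}$ to $\ka_1\in\wh T_1^\Gm$. The datum $(G_1,T_1,\ka_1)$ is special. Put $G_2=G\times_{G^{\rm ad}}G_1$. The images of $\ka$ and $\ka_1$ in $\wh T_2$ differ by an element of $Z(\wh G_2)^\Gm$.

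The map $G_2\to G$ is surjective, and its kernel is an anisotropic unramified torus. So every $b$ lifts to $G_2$, and parahoric subgroups map onto parahoric subgroups. Hence topologically unipotent elements of parahoric subgroups lift to such elements. Apply Lemma~\ref{L:isog} to $G_2\to G_1$ and $G_2\to G$. This gives (Gr) at the elements with strongly regular image in $G^{\rm ad}$. They are dense, and both sides of \eqref{Eq:main} are locally constant.
\end{proof}

\section{The character identity}

\subsection{Main Theorem}

\begin{Thm}\label{T:main}
Let $E$ be any non-archimedean local field, $(G,T,\ka)$ a datum over $E$, and $\theta$ a character of $\ov T(k)$. Let $\gm\in G_b(E)$ be compact and strongly regular. Then
\[
\chi^\ka_{G,\theta}(\gm)=U\chi^1_{H,\theta}(\gm)
\]
in each of the following cases:

{\rm(a)} $\gm$ is elliptic;

{\rm(b)} $\theta$ is non-singular.
\end{Thm}

To include non-compact elements, let $A$ be the maximal split torus in the center of $G$, so that $T(E)=T(\cO)A(E)$. There is a character $\lambda$ of $A(E)$ with $\Delta(z\gm_H,z\gm)=\lambda(z)\Delta(\gm_H,\gm)$ \cite[\S4.4]{LS}. By \eqref{Eq:FL} it is trivial on $A(\cO)$. For a depth zero character $\theta$ of $T(E)$, let $\theta_H$ be the character which equals $\theta$ on $T(\cO)$ and $\theta\lambda^{-1}$ on $A(E)$. Let $\iota:T\hra H$ be the inclusion.

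\begin{Cor}\label{C:main}
Let $G'$ be any inner form of $G$, let $a_0:T\hra G'$ be stably conjugate to the inclusion, and let $\theta$ be a non-singular depth zero character of $T(E)$.

{\rm(a)} The function $\chi_{\iota,1,\theta_H}$ on $H(E)$ is stable. For a suitable normalization of the transfer factor, its transfer to $G'(E)$ equals $\chi_{a_0,\ka,\theta}$ on the strongly regular set. In characteristic zero this is an equality of distributions.

{\rm(b)} The conclusions of \cite[Thm.~2.1.6]{KV1} hold without property $(vg)_{a_0}$. That is, $\chi_{a_0,\ka,\theta}$ is $\mathcal E_{([a_0],\ka)}$-stable, and it is $(a_0,a_0';\ka)$-equivalent to $\chi_{a'_0,\ka,\theta}$ for every stably conjugate embedding $a_0'$ into an inner form. In positive characteristic they hold in the pointwise form \cite[Thm.~2.1.10]{KV1}.
\end{Cor}

\begin{Rem}
For $\theta$ in general position, $\wh T^\Gm$ is the whole centralizer of the Langlands parameter, so we obtain all the endoscopic identities of the packet. For other non-singular $\theta$ the centralizer can be larger. As in \cite{KV1,FKS}, its remaining elements are not treated.
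\end{Rem}

For the rest of this section $E$ has characteristic zero, except in \ref{E:proofcor}.

\subsection{The elliptic pairing}

In this subsection we assume that $Z(G)^0$ is anisotropic. Then $T(E)=T(\cO)$, every elliptic element is compact, and every elliptic torus $S$ has $\wh S^\Gm$ finite and dual to $H^1(E,S)$.

\begin{Emp}
For class functions on the elliptic set of $\bigsqcup_bG_b(E)$ put
\[
\lan f,f'\ran=\int D_G(\gm)\sum_{\gm'}f(\gm')\ov{f'(\gm')}\,d\gm .
\]
The integral is over the elliptic stable classes $\gm$. The measure is locally the Haar measure of total mass one on the centralizer $S(E)$. The sum is over the $|H^1(E,S)|$ conjugacy classes $\gm'$ in the stable class. This is the sum over $b$ of the usual elliptic pairings.

For an admissible $a:T\hra G_b$ put $R_{a,\theta}(\gm)=\sum_{g\in G_b(E)/G_a}\phi_{a,\theta}(g^{-1}\gm g)$ on $G_b(E)$, and $R_{a,\theta}=0$ on the other forms. Then
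\[
\chi^\ka_{G,\theta}=\sum_{\inv(a)\in H^1(E,T)}\ka(a)R_{a,\theta}.
\]
Call $\theta$ {\em regular} if it is non-trivial, non-singular, and not fixed by any non-trivial element of $W^\Gm$. A character which is regular for $G$ is regular for $H$.
\end{Emp}

\begin{Lem}\label{L:pairing}
{\rm(a)} Let $\tau$ be a class function on $G_b(E)$ with $D_G^{1/2}\tau$ locally bounded. Then $\lan\tau,R_{a,\theta}\ran=\int_{G_a}\tau\,\ov{\phi_{a,\theta}}$, where $G_a$ has volume one. If $\tau$ is the character of a virtual representation, this number is an integer.

{\rm(b)} If $\theta$ is regular, then $\|\chi^\ka_{G,\theta}\|^2=|H^1(E,T)|$ and $\lan\chi^\ka_{G,\theta},\chi^\ka_{G,1}\ran=0$.
\end{Lem}

\begin{proof}
(a) Let $P$ be a proper parabolic subgroup of $G_b$ with unipotent radical $N$. As $x_a$ is a vertex, $P(E)\cap G_a$ maps into a proper parabolic subgroup of $L_a$, and $N(E)\cap G_a$ maps onto its unipotent radical. As $\ov T$ is elliptic, the Harish-Chandra restrictions of $R^\theta_{\ov T}$ vanish. Hence $\int_{N(E)}\phi_{a,\theta}(xn)\,dn=0$ for $x\in P(E)$. So the non-elliptic regular orbital integrals of $\phi_{a,\theta}$ vanish, and the equality follows from the Weyl integration formula. For $\tau=\Theta_\pi$ the integral is the scalar product of $\pi^{G_a^+}$ with $R^\theta_{\ov T}$.

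(b) We have $R_{a,\theta}=\pm\Theta_{\pi_{a,\theta}}$. By cuspidality, the $G_{a'}^+$-invariants of $\pi_{a,\theta}$ are the sum of the Deligne--Lusztig representations attached to $(a'',\theta)$, where $a''$ runs over the conjugates of $a$ with $x_{a''}=x_{a'}$, modulo $\approx$. By (a) and \cite[Thm.~6.8]{DL}, the $R_{a,\theta}$ are therefore orthonormal, and they are orthogonal to all the $R_{a',1}$.
\end{proof}

\begin{Emp}\label{E:large}
{\bf Large residue fields.} Let the datum be special, with $G\neq T$. The phrase ``$q$ is large'' will mean that $q$ exceeds a bound depending only on the root datum of $(G,T)$ with its Galois action. Call $t\in\ov T(k)$ {\em very regular} if it is killed by no root and fixed by no non-trivial element of $W$. By counting points, the proportion $\epsilon$ of elements which are not very regular is $O(1/q)$. The same count on the torus dual to $\ov T/Z(G)$ shows that for large $q$ there is a regular $\theta$ trivial on $Z(G)(k)$.
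\end{Emp}

\subsection{The stable case}

\begin{Prop}\label{P:stable}
A special datum with $G\ne T$, $H=G$ and $q$ large has property {\rm(Gr)}.
\end{Prop}

\begin{proof}
By Lemma~\ref{L:isog}(b) we may assume that $\ka=1$. Choose a regular $\theta$ and put $f=\chi^1_{G,\theta}$. We show that $f$ is constant on elliptic stable classes.

Fix a faithful self-dual representation $V$ of $\wh G$, of dimension $d$. For an elliptic $\gm$ with centralizer $S$ and $\nu\in X_*(S)$, let $\gm_\nu$ be the stable conjugate of $\gm$ whose invariant is the image of $\nu$ in $X_*(S)_\Gm=H^1(E,S)$. Define an operator $\mathcal A$ by
\[
\mathcal Af(\gm)=\sum_{\nu\in X_*(S)}\dim V[\nu]\,f(\gm_\nu),
\]
where $V[\nu]$ is the weight space. On each stable class $\mathcal A$ is a convolution on $H^1(E,S)$, with eigenvalues $\Tr(\xi,V)$ for $\xi\in\wh S^\Gm$. These lie in $[-d,d]$, and equal $d$ only for $\xi=1$. Thus $0\le d-\mathcal A\leq2d$, and the kernel of $d-\mathcal A$ consists of the stable functions.

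For an irreducible representation of $\wh G$ in place of $V$, \cite[Thm.~6.5.2]{HKW} says that this operator sends the character of a representation of finite length to the character of a virtual representation of finite length, on the elliptic set. (Up to sign, the latter is the cohomology of a space of local shtukas.) So $\mathcal Af$ is a virtual character. By Lemma~\ref{L:pairing}(a), the number $m=\lan(d-\mathcal A)f,f\ran$ is a non-negative integer.

Let $\Omega$ be the union of the stable classes of the elements $t\in T(\cO)$ with very regular reduction. On the stable class of $t$ we have $D_G=1$, and $f=\sum_{w\in W^\Gm}\theta(wt)$ by Lemma~\ref{L:red}(a). Hence $f1_\Omega$ is stable, and
\[
\|f1_\Omega\|^2=\frac{|H^1(E,T)|}{|W^\Gm|\,|\ov T(k)|}\sum_{t\ {\rm very\ regular}}\Bigl|\sum_{w\in W^\Gm}\theta(wt)\Bigr|^2 .
\]
If the sum is extended to all of $\ov T(k)$, the right side becomes $|H^1(E,T)|=\|f\|^2$. So $\|f-f1_\Omega\|^2\leq\epsilon\,|W|\,|H^1(E,T)|$. Therefore $m\leq2d\,\|f-f1_\Omega\|^2<1$ for large $q$. Hence $m=0$, and $f$ is stable.
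\end{proof}

\subsection{Base change}

In this subsection the datum is special.

\begin{Emp}\label{E:twisted}
{\bf Twisted transfer.} Suppose that $T$ splits over $E_n$. For $\dt\in G(E_n)$ put $N\dt=\dt\si(\dt)\cdots\si^{n-1}(\dt)$. Our endoscopic datum defines an unramified endoscopic datum for $\operatorname{Res}_{E_n/E}G$ twisted by $\si$, with the same group $H$ \cite{Ko3}. We use three known facts, valid for every $p$.

(i) Let $N\dt=c\gm_0c^{-1}$, where $\gm_0\in G(E)$ is strongly regular with centralizer $S$, and $c\in G(\breve E)$. The classes $\gm_H$ matching $\dt$ are those matching $\gm_0$. Up to a non-zero constant, the twisted discriminant of $\dt$ is $D_G(\gm_0)$, and the twisted transfer factor is
\[
\Delta(\gm_H,\gm_0)\,\lan c^{-1}\dt\si(c),\xi\ran .
\]
The pairing is the one between $\si$-conjugacy classes in $S(\breve E)$ and $\wh S^\Gm$. This is \cite[Cor.~A.2.10]{Ko3}, in the form \cite[Thm.~5.6.2]{KS}.

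(ii) The twisted transfer of a stable finite linear combination of tempered characters of $H(E)$ is a finite linear combination of twisted characters of irreducible $\si$-stable representations of $G(E_n)$ \cite[Ch.~XI]{MW}.

(iii) Every function in the spherical Hecke algebra of $G(E_n)$ has a $K_H$-biinvariant transfer. This is reduced in \cite{LMW} to the case where the endoscopic group is a torus, and that case is proved for all $p$ in \cite{LW}.
\end{Emp}

\begin{Prop}\label{P:orth}
Let $h$ be a stable finite linear combination of characters of irreducible cuspidal representations of $H(E)$ without non-zero $K_H$-fixed vectors. Then $\lan Uh,R_{a,1}\ran=0$ for every admissible $a:T\hra G_b$.
\end{Prop}

\begin{proof}
Choose $n_0$ such that $T$ splits over $E_{n_0}$ and $b$ is a cocycle of $\operatorname{Gal}(E_{n_0}/E)$. Let $n$ be a positive multiple of $n_0$. We write $b$ also for $b_\si\in G(E_n)$. Then $G_b(E_n)=G(E_n)$, with Frobenius $\si_b=\Int b\circ\si$.

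{\bf Step 1.} Let $\wt\tau$ be the twisted transfer of $h$ to $G(E_n)$. By \ref{E:twisted}(ii) it is a finite linear combination of twisted characters. The center of $H(E)$ is compact, so $h$ is supported on compact elements. Hence $\wt\tau(\dt)=0$ unless $N\dt$ is compact. By \ref{E:twisted}(iii), $\wt\tau$ kills the spherical Hecke algebra. Theorem~\ref{T:Iwahori} shows that no representation occurring in $\wt\tau$ has non-zero Iwahori-fixed vectors. Therefore
\begin{equation}\label{Eq:van}
\int_{G(E_n)}\wt\tau(\dt b)f(\dt)\,d\dt=0
\end{equation}
whenever $f$ is compactly supported and biinvariant under some Iwahori subgroup of $G(E_n)$.

{\bf Step 2.} Let $P_n\subset G_b(E_n)$ and $\breve P\subset G_b(\breve E)$ be the parahoric subgroups of $x_a$. By Lang's theorem, each $\dt\in P_n$ can be written as $y^{-1}\si_b(y)$ with $y\in\breve P$. Put $\gm=\si_b^n(y)y^{-1}\in G_a$. This is the Shintani correspondence between $\si_b$-conjugacy classes in $P_n$ and conjugacy classes in $G_a$. At every finite level it is a bijection which preserves the orders of centralizers. So it preserves the Haar measures of total mass one.

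We have $\gm=yN(\dt b)y^{-1}$. Suppose that $\gm$ is strongly regular, and write $N(\dt b)=c\gm_0c^{-1}$ as in \ref{E:twisted}(i). Then $\inv(\gm_0,\gm)$ is the class of
\[
(yc)^{-1}b\,\si(yc)=c^{-1}\dt b\,\si(c).
\]
Comparing \ref{E:twisted}(i) with \eqref{Eq:equiv}, we get
\begin{equation}\label{Eq:Sh}
\wt\tau(\dt b)=C\cdot Uh(\gm)
\end{equation}
with a constant $C\neq0$.

{\bf Step 3.} Let $\mathcal B$ be the flag variety of $L_a$, with Frobenius $F$. Let $w$ be the type of $\ov T$ in the Weyl group of $L_a$, and let $X_w\subset\mathcal B$ be the Deligne--Lusztig variety. For $\dt\in P_n$, let $\varphi(\dt)$ be the number of $B\in\mathcal B(k_n)$ such that $(B,\ov\dt\cdot FB)$ is in relative position $w$. The function $\varphi$ is a multiple of the average of the $\si_b$-conjugates of the characteristic function of $IwI$, where $I\subset P_n$ is a $\si_b$-stable Iwahori subgroup. So \eqref{Eq:van} holds for $f=\varphi$.

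The substitution $B'=\ov yB$ and the trace formula give, as in \cite{DM},
\[
\varphi(\dt)=\#\{B'\in X_w:F^nB'=\ov\gm B'\}=\sum_i(-1)^i\Tr\bigl(\ov\gm^{-1}F^n,H^i_c(X_w)\bigr).
\]
Together with \eqref{Eq:Sh} this yields
\[
\int_{G_a}Uh(\gm)\sum_i(-1)^i\Tr\bigl(\ov\gm^{-1}F^n,H^i_c(X_w)\bigr)\,d\gm=0
\]
for all $n=n_0r$ with $r\geq1$. The operator $F^{n_0}$ is invertible and commutes with $L_a(k)$. So the left side is a linear combination of $r$-th powers of non-zero numbers, and it must vanish for $r=0$ as well. For $r=0$ it equals $\lan Uh,R_{a,1}\ran$, by Lemma~\ref{L:pairing}(a).
\end{proof}

\subsection{The unstable case}

\begin{Emp}\label{E:Arthur}
{\bf Elliptic characters.} We recall three results of Arthur. An elliptic tempered virtual character is determined by its restriction to the elliptic set \cite{Ar1}. On a quasi-split group, it is stable if this restriction is stable \cite[Thm.~6.1]{Ar2}. The transfer of a stable one from an elliptic endoscopic group is again an elliptic tempered virtual character \cite[Thm.~6.2]{Ar2}. Characters of unitary cuspidal representations are of this kind.
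\end{Emp}

\begin{Prop}\label{P:unstable}
Let $(G,T,\ka)$ be a special datum with $H\neq G$ and $q$ large. Suppose that Theorem~\ref{T:main}(a) holds over $E$ for all data with fewer roots. Then $(G,T,\ka)$ has property {\rm(Gr)}.
\end{Prop}

\begin{proof}
Choose a regular $\theta$ trivial on $Z(G)(k)$. Put
\[
h=\chi^1_{H,\theta},\qquad f=\chi^\ka_{G,\theta},\qquad f_1=\chi^\ka_{G,1},\qquad g=Uh-f,
\]
where $g$ is considered on the elliptic set. We show that $g=0$.

By the assumption for $(H,T,1)$, the function $h$ is constant on the elliptic stable classes in the union of the pure inner forms of $H$. By \ref{E:Arthur}, the corresponding cuspidal virtual character of $H(E)$ is stable. Its constituents have no $K_H$-fixed vectors, since $\theta\neq1$. So $\lan Uh,f_1\ran=0$ by Proposition~\ref{P:orth}. Also $\lan f,f_1\ran=0$ by Lemma~\ref{L:pairing}(b). Hence $\lan g,f_1\ran=0$.

By Proposition~\ref{P:descent}, $g$ vanishes at $\gm=\dt u$ unless $\dt$ is central. If $\dt$ is central, then $f(\gm)=\theta(\dt)f_1(\gm)=f_1(\gm)$. Therefore
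\begin{equation}\label{Eq:gf}
\lan g,f\ran=\lan g,f_1\ran=0.
\end{equation}

Next we compute $\|Uh\|$. As $Z(G)$ is connected, the derived group of $\wh G$ is simply connected, so the stabilizer of $\ka$ in $W$ is $W_H$. Thus distinct classes $\gm_H$ matching a given elliptic $\gm$ give distinct characters $\xi$ of $H^1(E,S)$. By \eqref{Eq:equiv},
\[
D_G(\gm)\sum_{\gm'}|Uh(\gm')|^2=|H^1(E,S)|\sum_{\gm_H}D_H(\gm_H)|h(\gm_H)|^2 .
\]
The map $\gm_H\mapsto\gm$ on stable classes is locally measure preserving. So $\|Uh\|$ equals the norm of $h$ on the pure inner forms of $H$. Lemma~\ref{L:pairing}(b), for $H$ and for $G$, now gives
\[
\|Uh\|^2=|H^1(E,T)|=\|f\|^2.
\]
By \eqref{Eq:gf} we get $\|g\|^2=\|Uh\|^2-\|f\|^2=0$.
\end{proof}

\subsection{Small residue fields}

\begin{Prop}\label{P:small}
Let $(G,T,\ka)$ be a special datum over $E$. Suppose that its base change to $E_m$ has property {\rm(Gr)} for all large $m$ prime to the degree of the splitting field of $T$. Then it has property {\rm(Gr)} over $E$.
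\end{Prop}

\begin{proof}
Fix an elliptic topologically unipotent $u\in G_b(E)$ with centralizer $S$. Let $N$ be divisible by the degrees of the splitting fields of $T$ and $S$, and let $m\equiv1\bmod N$. The Galois groups of $E$ and $E_m$ have the same images in the automorphism groups of $X_*(T)$, $X_*(S)$ and $J(u)$. The restriction maps on $H^1(\cdot,T)$ and $H^1(\cdot,S)$ are given on coinvariants by multiplication by $m$, so they are the identity. Hence the same representatives of the classes $a$, of the stable conjugates of $u$, and of the matching $u_H$ can be used for all these $m$. By Lemma~\ref{L:red}(b), the set of integral $u_H$ is also independent of $m$.

Call a function of $m$ {\em exponential} if it has the form $\sum c_i\alpha_i^m$ with $\alpha_i\neq0$, and {\em rational} if it is a quotient of an exponential function by a nowhere vanishing one. Rational functions form a ring, and a rational function which vanishes for all large $m$ vanishes for $m=1$. So it is enough to show that both sides of \eqref{Eq:main} over $E_m$ are rational.

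Consider $R_{a,1}(u)$ over $E_m$. It is $|L_a(k_m)|^{-1}$ times the sum of the Green function at $g^{-1}ug$, taken over the cosets $g$ of the pro-unipotent radical such that $g^{-1}ug$ lies in the parahoric subgroup. By \ref{E:fixed} and the anisotropy of the center, these $g$ lie in a bounded subset of $G_b(\breve E)$ independent of $m$. So they are the $k_m$-points of a fixed perfect $k$-scheme $Y$, perfectly of finite type \cite{Zh}, and $g\mapsto g^{-1}ug$ defines a morphism $Y\to L_a$. For every $m$, the Green function of $L_a(k_m)$ is the trace of Frobenius on a fixed complex of sheaves on $L_a$, restricted to unipotent elements \cite[Thm.~1.14 and Prop.~8.15]{Lu}. By the trace formula, $R_{a,1}(u)$ is rational.

The same argument applies to $H$. With the constant sheaf, it applies to the orbital integrals of $1_{K_G}$ and $1_{K_H}$. The discriminants are exponential. So by \eqref{Eq:FL} and \eqref{Eq:equiv}, $\Delta(u_H,u)$ is rational for integral $u_H$.
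\end{proof}

\subsection{Proof of the Main Theorem}

\begin{Emp}
{\bf Proof of Theorem~\ref{T:main}(a) in characteristic zero.} We argue by induction on the number of roots, for all fields of characteristic zero at once. If there are no roots, then $G=H=T$ and both sides equal $\lan b,\ka\ran\theta(\gm)$. Otherwise, Propositions~\ref{P:stable} and \ref{P:unstable} give (Gr) for the special data with the given number of roots when $q$ is large. Proposition~\ref{P:small} removes the condition on $q$, and Corollary~\ref{C:special} extends (Gr) to all data. Proposition~\ref{P:descent} then gives the identity at all compact elliptic elements.\qed
\end{Emp}

\begin{Emp}
{\bf Proof of Theorem~\ref{T:main}(b) in characteristic zero.} Extend $\theta$ to a unitary character of $T(E)$. Consider the cuspidal virtual characters $\Theta=\ka(a_0)\chi_{a_0,\ka,\theta}$ of $G_b(E)$ and $\Theta_H=\chi_{\iota,1,\theta_H}$ of $H(E)$. They are supported on products of elements of $A(E)$ with compact elements. By part (a) for $(H,T,1)$ and \ref{E:Arthur}, $\Theta_H$ is stable.

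The functions $\Theta$ and $U\Theta_H$ transform in the same way under $A(E)$. So by part (a) and \eqref{Eq:char} they agree on the elliptic set. By \ref{E:Arthur} both are elliptic tempered virtual characters, hence they are equal.\qed
\end{Emp}

The case of positive characteristic is deduced from this in Appendix B.

\begin{Emp}\label{E:proofcor}
{\bf Proof of Corollary~\ref{C:main}.} Here $E$ is arbitrary. Using the action of $A(E)$, we need only consider compact elements. Stability on $H$ is Theorem~\ref{T:main}(b) for $(H,T,1)$.

By Lemma~\ref{L:sharp}, $G'$ embeds into some $G^\sharp_b$, and $\ka$ lifts to $\ka^\sharp$. Extend $\theta$ from $\ov T(k)$ to $\ov{T^\sharp}(k)$. As in Lemma~\ref{L:isog}, $\chi_{a_0,\ka,\theta}$ is the restriction of $\ka^\sharp(a_0)^{-1}\chi^{\ka^\sharp}_{G^\sharp,\theta}$, and $\chi^1_{H,\theta}$ is the restriction of $\chi^1_{H^\sharp,\theta}$. The restriction $\Delta_{a_0}$ of $\ka^\sharp(a_0)^{-1}\Delta^\sharp$ is a normalization of the transfer factor for $G'$. So (a) follows from Theorem~\ref{T:main}(b).

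For (b), let $\gm\in G'(E)$ be strongly regular with centralizer $S$, and let $\ov\xi\in\pi_0(\wh S^\Gm/Z(\wh G)^\Gm)$. As in \cite{KV1}, put
\[
F(\gm,\ov\xi)=\sum_{\gm'}\lan\inv(\gm,\gm'),\ov\xi\ran^{-1}\chi_{a_0,\ka,\theta}(\gm'),
\]
summed over the classes in $G'(E)$ stably conjugate to $\gm$. By (a) and \eqref{Eq:equiv},
\[
F(\gm,\ov\xi)=|\pi_0(\wh S^\Gm/Z(\wh G)^\Gm)|\sum_{\gm_H}\Delta_{a_0}(\gm_H,\gm)\bigl(D_H(\gm_H)/D_G(\gm)\bigr)^{1/2}\chi^1_{H,\theta}(\gm_H),
\]
where $\gm_H$ runs over the matching classes whose element $\xi$ maps to $\ov\xi$. So $F(\gm,\ov\xi)=0$ unless $(S,\ov\xi)$ comes from $H$. This is the first assertion of \cite[Thm.~2.1.10]{KV1}.

Now replace $(a_0,\gm)$ by a stably conjugate pair $(a_0',\gm')$ in another inner form. The term of $\gm_H$ is multiplied by $\lan\inv(\gm,\gm'),\xi^\sharp\ran\lan\inv(a_0,a'_0),\ka^\sharp\ran^{-1}$, computed in $G^\sharp$. This is the relative invariant of \cite[1.5.5]{KV1}, by \cite[Lem.~1.5.7(d),(e)]{KV1}; the proof of (d) applies without change to pure inner twistings. Under the admissibility hypothesis of \cite[Thm.~2.1.10]{KV1} it does not depend on $\gm_H$, and the second assertion follows. In characteristic zero the two assertions imply the conclusions of \cite[Thm.~2.1.6]{KV1}, by \cite[Prop.~1.7.4]{KV1}.\qed
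\end{Emp}

\appendix

\section{Twisted characters supported on compact elements}

\subsection{Formulation of the result}

The following theorem is a twisted relative of the linear independence theorem of Evens and Mirkovi\'c \cite{EM}. Let $G$ be an unramified group whose center is an anisotropic torus, and suppose that $G$ splits over $E_n$. Let $I\subset K=G(\cO_{E_n})$ be a $\si$-stable Iwahori subgroup. For an irreducible $\si$-stable representation $\pi$ of $G(E_n)$, choose an operator $A_\pi\neq0$ with $A_\pi\pi(g)=\pi(\si g)A_\pi$.

\begin{Thm}\label{T:Iwahori}
Let $\wt\tau(f)=\sum_\pi c_\pi\Tr(\pi(f)A_\pi)$ be a finite sum over pairwise non-isomorphic $\pi$, with all $c_\pi\neq0$. Suppose that $\wt\tau$ vanishes on the set of $\dt$ with $N\dt$ non-compact, and that it kills all $K$-biinvariant functions. Then $\pi^I=0$ for every $\pi$ in the sum.
\end{Thm}

\subsection{Proof of Theorem~\ref{T:Iwahori}}

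Let $\cH$ be the Iwahori--Hecke algebra of $G(E_n)$. It has Bernstein generators $T_s$, for the finite simple reflections $s$, and $\vartheta_x$, for $x$ in the cocharacter lattice $X$. For a set $J$ of simple roots, let $\cH_J$ be the subalgebra generated by the $\vartheta_x$ and the $T_s$ with $s\in W_J$. The restriction $\tau$ of $\wt\tau$ to $\cH$ is a combination of twisted traces of the pairwise non-isomorphic simple modules $V=\pi^I\ne0$. We call these the {\em constituents}, and must show that there are none.

For a weight $\chi:X\to\mathbb C^\times$ of a constituent, put $\re\chi=\log|\chi|$. The central character of $\pi$ is $\si$-invariant and $X_*(Z(G))^\si=0$. Hence $\re\chi$ lies in the span of the roots. We fix a scalar product on this span, invariant under $\si$ and the Weyl group.

\medskip
{\bf Step 1: $\tau$ vanishes on $\cH_J$ for every proper $\si$-stable $J$.} Let $P$ be the standard parabolic subgroup of type $J$, with Levi subgroup $M$ and modulus character $\dt_P$. Choose a dominant $\si$-invariant $\mu\in X$ with stabilizer $W_J$.

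Let $f\in\cH_J$. For large $r$, the element $\vartheta_\mu^rf$ is supported on cosets $ImI$, where $m\in M(E_n)$ is positive with respect to $P$ and $\dt_P(m)<1$ \cite[\S\S6--7]{BK}. For positive $m_1,m_2$ we have $Im_1Im_2I=Im_1(I\cap M)m_2I$. So if $\dt\in ImI$, then $(N\dt)^i\in Im_iI$ with $m_i\in M(E_n)$ and $\dt_P(m_i)=\dt_P(m)^{ni}$. Thus $N\dt$ is not compact.

It follows that $\tau(\vartheta_\mu^rf)=0$ for large $r$. Since $\vartheta_\mu$ is invertible and the modules are finite-dimensional, this holds for $r=0$ too.

\medskip
{\bf Step 2: every constituent is tempered.} We use the Langlands classification \cite[Thm.~2.2.4]{So}. A simple module $V$ is the unique simple quotient of $\cH\otimes_{\cH_J}V_J$, for a unique pair $(J,V_J)$ of the following kind. There is a dominant $\nu$ with stabilizer $W_J$, and $V_J$ is a simple $\cH_J$-module whose weights have real parts in $\nu-\sum_{\alpha\in J}\mathbb R_{\geq0}\alpha$. The module $V$ is tempered if and only if $\nu=0$.

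Choose a constituent $V=\pi^I$ with $|\nu|$ maximal, and suppose that $\nu\neq0$. By uniqueness, $J$ and the isomorphism class of $V_J$ are $\si$-stable. Let $V'$ be any constituent, with data $(J',V'_{J'},\nu')$. Its weights have the form $w\chi'$, where $\chi'$ is a weight of $V'_{J'}$ and $w$ is minimal in $wW_{J'}$. Suppose that $w\chi'$ is a weight of $V_J$. Since $w$ takes $J'$ to positive roots,
\[
|\nu|^2=(\re w\chi',\nu)\leq(w\nu',\nu)\leq|\nu|^2 .
\]
Hence $w\nu'=\nu$, and so $\nu'=\nu$, $J'=J$ and $w=1$.

Consequently $V_J$ occurs in $V'|_{\cH_J}$ only if $V'=V$, and it occurs there exactly once. In particular, $A_\pi$ preserves the submodule $V_J\subset V$. Choose $f\in\cH_J$ which acts as $A_\pi^{-1}$ on $V_J$ and as zero on all other $\cH_J$-composition factors of all the constituents. The intertwining operators preserve the socle filtrations, so $\tau(f)=c_\pi\dim V_J\neq0$. This contradicts Step 1.

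\medskip
{\bf Step 3: all weights are unitary.} The formulas $T_s\mapsto-q^nT_s^{-1}$ and $\vartheta_x\mapsto\vartheta_{-x}$ define an involution of $\cH$. It commutes with $\si$ and preserves every $\cH_J$. So the pull-back of $\tau$ also satisfies the conclusion of Step 1, and Step 2 applies to it. Thus for every weight $\chi$ of a constituent, both $\re\chi$ and $-\re\chi$ are non-positive combinations of simple roots. Hence $\re\chi=0$.

\medskip
{\bf Step 4.} By Step 3, each constituent is a subquotient of a unitary unramified principal series. As the center of $G$ is connected, the stabilizer of a weight in the Weyl group is generated by the reflections in the roots of its connected centralizer in $\wh G$. So this principal series is irreducible \cite{Kat}. Therefore $\pi^K$ is a line for every constituent, and $A_\pi$ acts on it by a non-zero scalar. The restriction of $\wt\tau$ to the spherical Hecke algebra is then a combination of distinct characters with non-zero coefficients. It vanishes by hypothesis, so there are no constituents.\qed

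\section{Positive characteristic}

\subsection{A uniform bound}

In this subsection $E$ is arbitrary. We make the submersion principle of Harish-Chandra \cite{HC} quantitative. Let $o$ be a vertex of the building of $G_b(E)$. Let $\mathcal G$ be its parahoric group scheme, $G_o=\mathcal G(\cO)$, and $G_{o,r}$ the $r$-th congruence subgroup. Let $\mathcal P$ run over the closures in $\mathcal G$ of the minimal parabolic subgroups adapted to a fixed apartment through $o$. They are smooth.

\begin{Lem}\label{L:radius}
Let $\gm\in G_o$ be strongly regular.

{\rm(a)} There is an $e\geq0$ such that $\varpi^e$ kills the cokernel of
\[
\Lie\mathcal G\oplus\Lie\mathcal P\to\Lie\mathcal G,\qquad(X,Y)\mapsto(\Ad(g\gm g^{-1})^{-1}-1)X+Y,
\]
for all $g\in G_o$ and all $\mathcal P$.

{\rm(b)} Let $\theta$ be non-singular. Then $\int_{G_o}\phi_{a,\theta}(g\gm g^{-1})\,dg=0$ whenever the distance from $o$ to $x_a$ exceeds $c(e+1)$, where $c$ depends only on the root system.
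\end{Lem}

\begin{proof}
(a) Over $E$, a linear form which kills the image is fixed by the centralizer of $g\gm g^{-1}$. This is a maximal torus, so the orbit of the form is closed. The form also kills a parabolic subalgebra, so the closure of its orbit contains zero. Hence the form is zero, and the map is surjective over $E$. Now use the compactness of $G_o$.

(b) Conjugating by $G_o$, we may assume that $x_a$ lies in the fixed apartment. Choose $\mathcal P$ whose roots are non-negative on $x_a-o$. Then $P_1=\mathcal P(\cO)\cap G_{o,1}$ is contained in $G_a^+$. So the integral is that of $\phi_{a,\theta}$ against the push-forward $\mu$ of the Haar measure under
\[
G_o\times P_1\to G_o,\qquad(g,x)\mapsto g\gm g^{-1}x .
\]
Up to automorphisms of the lattices, the differential of this map is the one in (a). Apply Hensel's lemma on each coset of the $(e+1)$-st congruence subgroup of the source. It shows that $\mu$ is right invariant under $G_{o,r}$ with $r=2e+1$.

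Choose simple roots of $L_a$ for which $x_a-o$ is dominant. As $x_a$ is a vertex, they span the root space. So if $x_a$ is as far from $o$ as stated, then $\beta(x_a-o)\geq r$ for some simple root $\beta$. The image of $G_{o,r}\cap G_a$ in $L_a(k)$ then contains the unipotent radical of a proper parabolic subgroup, namely the opposite of the maximal one defined by $\beta$. Since $\pm R^\theta_{\ov T}$ is cuspidal, the right average of $\phi_{a,\theta}$ over $G_{o,r}$ is zero.
\end{proof}

The sum \eqref{Eq:chi} over a ball centered at $o$ is a linear combination of the integrals in (b). So it stabilizes, locally uniformly in $\gm$, once the radius exceeds $c(e+1)$.

\subsection{Proof of Theorem~\ref{T:main} in positive characteristic}

\begin{Emp}
{\bf Close fields.} Let $E=k((\varpi))$. Let $E^{(i)}$ be obtained from the fraction field of the Witt ring $W(k)$ by adjoining an $i$-th root $\varpi_i$ of $p$. Its ring of integers modulo $\varpi_i^i$ is $\cO/\varpi^i$. A sequence $x_i\in E^{(i)}$ {\em converges} to $x\in E$ if, after multiplication by a fixed power of the uniformizers, all terms are integral and $x_i\equiv x$ modulo any given power for large $i$. Every bounded sequence has a convergent subsequence.

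The germs of convergent sequences form a henselian local ring $R$ with residue field $E$. This construction is due to Li-Huerta; we refer to \cite[\S2]{BI} for it and for the spreading out of tori and parahoric group schemes over it.

The groups $T\subset G$ and $T\subset H$ descend to $W(k)$, and $b$ has the form $\si\mapsto\lambda(\varpi)$. So the datum, $b$ and $\theta$ make sense over every $E^{(i)}$.
\end{Emp}

\begin{Emp}
{\bf Lifting.} By Lemma~\ref{L:red}(c), we may assume that $\gm$ lies in the parahoric subgroup of a vertex $o$. Points of smooth $R$-schemes lift from $E$ to $R$. So we can lift $\gm$ to a convergent sequence $\gm_i$. We also lift its stable conjugates in $G(E)$ and the matching elements $\gm_H$, together with the isomorphisms between their centralizers. The following assertions hold for large $i$.

(1) The splitting field of the centralizer $S$ lifts to a finite \'etale Galois cover of $R$. Hence $X_*(S)$ and $J(\gm)$ with their Galois actions, and the numbers $v(\alpha(\gm)-1)$, are the same for $\gm_i$ as for $\gm$. The invariants in $H^1(E,S)=X_*(S)_{\Gm,\rm tor}$ are also preserved \cite[\S2.2]{BI}. So full sets of representatives of stable conjugates and of matching classes lift to such sets.

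(2) For a fixed radius, the part of \eqref{Eq:chi} with $x_a$ in the ball of this radius around $o$ is the same for $\gm_i$ as for $\gm$. Indeed, it is indexed by finitely many cosets $gG_a$, for finitely many embeddings $a$. These lift. No other cosets occur over $E^{(i)}$, because bounded sequences have convergent subsequences. Whether $g^{-1}\gm g$ lies in $G_a$, and its image in $L_a(k)$, depend only on a finite truncation.

(3) The orbital integrals in \eqref{Eq:FL} are the same for $\gm_i$ as for $\gm$. This is proved in \cite[\S5]{BI}, and can be seen as follows. Let $\Lambda\subset S(E)$ consist of the values at $\varpi$ of the $E$-rational cocharacters of $S$, and give $S(E)/\Lambda$ volume one. Then each integral counts $\Lambda$-orbits of fixed points on $G(E)/K_G$ or $H(E)/K_H$. By \ref{E:fixed} and (1), all these orbits meet a bounded set independent of $i$, and we argue as in (2).
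\end{Emp}

\begin{Emp}
{\bf End of the proof.} By (3) and \eqref{Eq:FL}, for large $i$ the lift of $\gm_H$ is integral if and only if $\gm_H$ is, and in that case the transfer factors agree. By (1) the discriminants agree.

It remains to see that one radius in (2) computes $\chi^\ka_{G,\theta}(\gm_i)$ for all large $i$. If $\gm$ is elliptic, this follows from \ref{E:fixed} and (1), since $o$ is itself a fixed point. If $\theta$ is non-singular, it follows from Lemma~\ref{L:radius}. Indeed, by Nakayama's lemma the condition in part (a) of that lemma depends only on the reduction modulo $\varpi^{e+1}$, so one $e$ works for $\gm$ and for all $\gm_i$ with $i$ large. The same argument applies to $H$ and the integral $\gm_H$.

Thus each side of \eqref{Eq:main} at $\gm$ equals the corresponding side at $\gm_i$ for large $i$. The theorem for $E$ follows from the theorem for $E^{(i)}$.\qed
\end{Emp}

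\end{document}
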